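\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sp}{\mathbf S}
\newcommand{\Nd}{N_{\rm def}}

\title{Spin-wave free-energy asymptotics for Hubbard ferromagnets\\
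and other isotropic quantum ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the spin-wave formula for the low-temperature free energy of a
ferromagnet made of itinerant electrons. It holds for Hubbard models with
a half-filled, isolated and sufficiently narrow lowest band whose
projection is irreducible and admits localized Wannier functions. The
dimension and the repulsion \(U>0\) are arbitrary. As predicted by
Herring and Kittel \cite{HerringKittel1951}, the coefficient depends on
the model only through the stiffness of the exact one-magnon branch. We
deduce this from a theorem on rotation-invariant spin and fermion systems
with a locally stable polarized ground state, which also covers competing
and multi-spin exchange. Bloch's law for the magnetization in a weak
field follows.
\end{abstract}

\section{Introduction}

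A ferromagnet can be rotated at no cost in energy, and a slow modulation
of the rotation costs very little. Bloch quantized these modulations in
the Heisenberg model and treated the resulting magnons as an ideal Bose
gas \cite{Bloch1930}. Herring and Kittel argued that the conclusion does
not depend on localized spins or on the form of the exchange
\cite{HerringKittel1951}. In any isotropic ferromagnet, including one
formed by band electrons, the leading thermal contribution of the spins
should be fixed by a single matrix, the spin stiffness. This universality
is also the premise of the effective field theory of ferromagnets
\cite{Leutwyler1994}.

At fixed spin, the rigorous results concern the Heisenberg model. After
the bounds of Conlon and Solovej \cite{ConlonSolovej1991} and T\'oth
\cite{Toth1993}, the exact coefficient of the free energy was obtained by
Correggi, Giuliani and Seiringer in three dimensions \cite{CGS2015}.
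Napi\'orkowski and Seiringer settled the chain and proved the upper bound
in the plane \cite{NS2021}. Klippel completed the planar case
\cite{Klippel2026a} and treated nonnegative exchange of longer range
\cite{Klippel2026b}. For nonnegative finite-range exchange in three
dimensions, Bloch's law has recently been established even for the
spontaneous magnetization \cite{OpenAI2026}. In all these models the
Hamiltonian generates an exclusion process, and a magnon is an explicit
plane wave of single spin flips.

Neither property holds in the Hubbard model. Mielke and Tasaki proved
that its ground states are ferromagnetic when a suitable flat lowest band
is half filled \cite{Mielke1991,Tasaki1992,Mielke1993}. Tasaki extended
this to a family of models with dispersive bands
\cite{Tasaki1995,Tasaki2003}. Their magnons were studied by Kusakabe and
Aoki \cite{KusakabeAoki1994}, and Tasaki bounded the energy of one magnon
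from both sides \cite{Tasaki1996}. Such a magnon is a bound state of an
electron and a hole, dressed by excitations to higher bands. Information
on this sector does not determine the free energy, which involves a
positive density of magnons. To our knowledge, the prediction of Herring
and Kittel has not been proved for any model of itinerant electrons.

We prove it for flat-band ferromagnets with a band gap, and for all their
small hopping perturbations. Let \(d\geq1\), and let
\(\mathcal L=\Z^d\times\{1,\ldots,\nu\}\) be a lattice with \(\nu\)
orbitals per cell. Let \(\mathsf t,\mathsf t'\) be self-adjoint,
translation-invariant, finite-range operators on \(\ell^2(\mathcal L)\).
The Hubbard Hamiltonian is
\begin{equation}
 H_{\rm Hub}=\sum_{u,v\in\mathcal L}\sum_{\sigma=\uparrow,\downarrow}
 (\mathsf t+\lambda\mathsf t')_{uv}\,c^*_{u\sigma}c_{v\sigma}
 +U\sum_{u\in\mathcal L}n_{u\uparrow}n_{u\downarrow}.
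 \label{eq:hubbard}
\end{equation}
Write \(P\) for the projection onto \(\ker\mathsf t\), and \(2S\geq1\)
for its trace per cell. We make three assumptions.
\begin{itemize}
\item[(B1)] The flat band is lowest and isolated:
\(\mathsf t\geq\Delta(1-P)\) for some \(\Delta>0\).
\item[(B2)] The graph on \(\mathcal L\) with edges
\(\{u,v\}\) such that \(P_{uv}\ne0\) is connected.
\item[(B3)] There are functions \(\phi_1,\ldots,\phi_\nu\), decaying
faster than any power, whose translates form an orthonormal basis of
\(\ell^2(\mathcal L)\). The translates of the first \(2S\) of them span
the range of \(P\).
\end{itemize}
Condition (B2) is Mielke's criterion for ferromagnetism
\cite{Mielke1993}. Condition (B3) is automatic for real hopping in
\(d\leq3\) \cite{Panati2007}. Tasaki's models satisfy all three
conditions in every dimension, see Remark~\ref{rem:tasaki}.

We fix the density at \(2S\) electrons per cell. The polarized state
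fills the lowest band with up spins. Denote its energy per cell by
\(e_0\), and the free energy per cell at inverse temperature \(\beta\) by
\(e_0+f_{\rm Hub}(\beta)\). Let \(\varepsilon(p)\) be the lowest
excitation energy with momentum \(p\) and with \(S^3\) lowered by one.
Section~\ref{sec:model} gives the infinite-volume definitions.

\begin{theorem}[Spin-wave free energy of the Hubbard ferromagnet]
\label{thm:hubbard}
Under {\rm(B1)--(B3)}, for every \(U>0\) there is \(\lambda_0>0\) such
that the following holds for \(|\lambda|\leq\lambda_0\). There is a
positive definite matrix \(D\) with
\(\varepsilon(p)=p\cdot Dp+o(|p|^2)\), and
\begin{equation}
 \lim_{\beta\to\infty}\beta^{1+d/2}f_{\rm Hub}(\beta)
 =\int_{\R^d}\log\bigl(1-e^{-p\cdot Dp}\bigr)\frac{dp}{(2\pi)^d}
 =-\frac{\zeta(1+d/2)}{(4\pi)^{d/2}\sqrt{\det D}}.
 \label{eq:hubbard-law}
\end{equation}
\end{theorem}

No relation between \(U\) and \(\Delta\) is required, and neighbouring
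Wannier functions may overlap strongly. The model therefore need not be
close to any Heisenberg model. Theorem~\ref{thm:general} gives the same
law, uniformly in a weak field, for general isotropic spin and fermion
systems. Its main hypothesis is a local lower bound on the energy
density, which we verify for \eqref{eq:hubbard} in
Section~\ref{sec:hubbard}.

\subsection{Proof description}

In the Wannier basis the polarized state is a product state. Each cell
contains a distinguished spin-\(S\) multiplet, and we call its other
states defects. A defect costs energy of order one. Defects still cannot
be discarded: a magnon of momentum \(p\) carries them with probability of
order \(|p|^2\), which is the order of its own energy. We therefore
define the stiffness by minimizing over this dressing at a prescribed
gradient of the spin-flip amplitude. This is a cell problem of the kind
used in homogenization and in Varadhan's nongradient method
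\cite{Varadhan1993}. Lemma~\ref{lem:cell} approximates it from below in
finite cubes and from above by finitely many correctors.

For the lower bound on the free energy, we localize and remove high
energies as in \cite{CGS2015}. In boxes slightly larger than
\(\sqrt\beta\), the number of magnons is then at most a power of
\(\log\beta\). We freeze all magnons but one and extend the amplitude of
the remaining one to the occupied sites. Extension to collision
configurations is the technique of \cite{Klippel2026a,Klippel2026b},
where the extension is harmonic. We use a cruder extension and then
average over translations on the scale \(\beta^{1/4}\). The average makes
the amplitude locally affine and its dressing locally translation
invariant, so that the cell problem applies. It also gives small weight
to collisions. The resulting error is \(\beta^{-9/8}\) up to logarithms,
well below the thermal energy.

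For the upper bound we attach the correctors to smooth many-magnon
states. Rotation invariance makes the energy vanish wherever the wave
function is locally constant, even if several magnons meet there. Hence
collisions are negligible in every dimension.

For the Hubbard model, the repulsion controls only pairs of electrons on
the same site. Two commutator identities and a three-term relation extend
this control to every singlet pair in the lowest band, with a loss
polynomial in the distance. The decay of the Wannier functions absorbs
that loss.

\section{Model and further results}
\label{sec:model}

We describe the general class of ferromagnets and its one-magnon
dispersion. We then state the result in a magnetic field.

Each site of \(\Z^d\) carries a copy of a finite-dimensional Hilbert
space \(\mathfrak h\) with a unitary representation of \(SU(2)\) and spin
operators \(\Sp_x\). For fermions, \(\mathfrak h\) is graded by parity,
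rotations are even, and tensor products are graded. Fix an irreducible
subspace \(V\subset\mathfrak h\) of spin \(S>0\) and definite parity.
Reversing the grading of \(\mathfrak h\) does not change the observable
algebra, so we take \(V\) to be even.

Let \(|0\rangle,\ldots,|2S\rangle\) be the standard basis of \(V\), with
\(S^3|j\rangle=(S-j)|j\rangle\), and let \(\Omega=\bigotimes_x|0\rangle\).
For a finite set \(X\), let \(\Pi_X\) project onto the subspace of
\(V^{\otimes X}\) with total spin \(S|X|\). Put
\[
 R_{xy}:=1-\Pi_{\{x,y\}},\qquad
 R_\Lambda:=\sum_{\langle xy\rangle\subset\Lambda}R_{xy},\qquad
 \cN_\Lambda:=\sum_{x\in\Lambda}(S-S_x^3),
\]
where \(\langle xy\rangle\) denotes a nearest-neighbour bond. Write
\(B_n=\{-n,\ldots,n\}^d\), and let \(\mathbb E_X\) be the
trace-preserving conditional expectation onto observables in \(X\).

The Hamiltonian is the formal sum \(H=\sum_xw_x\) of the translates of an
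even, self-adjoint, \(SU(2)\)-invariant observable \(w\). We assume that
\(w\) is almost local, meaning that \(\|w-\mathbb E_{B_n}w\|\) decays
faster than any power of \(n\). We call the ferromagnet \emph{locally
stable} if, for some \(c_0>0\),
\begin{equation}
 \langle\Omega,w\Omega\rangle=0,\qquad
 w\geq c_0\sum_{j=1}^dR_{0e_j}.
 \label{eq:stability}
\end{equation}
The free energy per site is
\begin{equation}
 f(\beta,h):=-\lim_{n\to\infty}\frac1{\beta|B_n|}\log\Tr
 \exp\Bigl[-\beta\sum_{x\in B_n}\mathbb E_{B_n}w_x
           -\beta h\,\cN_{B_n}\Bigr].
 \label{eq:free-energy}
\end{equation}
As usual for summable interactions, the limit exists and does not depend
on boundary conditions. It is monotone in \(w\). It is unchanged by
\emph{regrouping}, that is, by replacing summands of \(w\) with their
translates.

Complete the basis of \(V\) to an orthonormal basis of \(\mathfrak h\)
made of \(S^3\)-eigenvectors of definite parity. The added vectors are
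the \emph{defects}, and \(\Nd\) counts the sites carrying one. A
\emph{configuration} assigns a basis vector to each site, equal to
\(|0\rangle\) outside a finite support. We identify it with the product
vector taken in lexicographic order. Translations then produce no signs,
and neither does changing a site within \(V\). The \emph{deficit} of a
configuration is the value of \(\sum_x(S-S_x^3)\).

Let \(\cZ\) be the set of configurations of deficit one. It consists of
the single spin flips \(\delta_x\) and the set \(\cZ^*\) of those
containing a defect. For \(\Theta:\cZ\to\C\), put
\begin{equation}
 \Theta_s:=\sum_{\supp\zeta\subset B_s}\Theta(\zeta)|\zeta\rangle,\qquad
 \cE_s(\Theta):=\langle\Theta_s,w\Theta_s\rangle,\qquad
 \cE(\Theta):=\lim_{s\to\infty}\cE_s(\Theta).
 \label{eq:energy-density}
\end{equation}
A \emph{Bloch wave} of momentum \(p\) is a function with
\(\Theta(\zeta+x)=e^{ip\cdot x}\Theta(\zeta)\) that vanishes outside
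finitely many translation classes \([\zeta]\). For a Bloch wave the limit
exists, by the proof of Lemma~\ref{lem:finite-range}, and equals its
energy per site. The one-magnon dispersion is
\begin{equation}
 \varepsilon(p):=\inf\Bigl\{\cE(\Theta):\ \Theta\text{ a Bloch wave of
 momentum }p,\ \sum_{[\zeta]}|\Theta(\zeta)|^2=1\Bigr\}.
 \label{eq:dispersion}
\end{equation}
We write \(\Li_a(z)=\sum_{j\geq1}z^jj^{-a}\).

\begin{theorem}[Universality of the spin-wave free energy]
\label{thm:general}
Under \eqref{eq:stability}, there is a positive definite matrix \(D\)
such that \(\varepsilon(p)=p\cdot Dp+o(|p|^2)\). For every
\(b_0<\infty\),
\begin{equation}
 \lim_{\beta\to\infty}\ \sup_{0\leq\beta h\leq b_0}
 \left|\beta^{1+d/2}f(\beta,h)
 +\frac{\Li_{1+d/2}(e^{-\beta h})}{(4\pi)^{d/2}\sqrt{\det D}}\right|=0.
 \label{eq:general-law}
\end{equation}
\end{theorem}

The free energy is concave in \(h\), so its one-sided derivatives
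converge as well. For \(b>0\), the magnetization
\(\mathfrak m=S-\partial_hf\) therefore obeys Bloch's law in a weak field,
\begin{equation}
 \lim_{\beta\to\infty}\beta^{d/2}\bigl(S-\mathfrak m(\beta,b/\beta)\bigr)
 =\frac{\Li_{d/2}(e^{-b})}{(4\pi)^{d/2}\sqrt{\det D}}.
 \label{eq:bloch}
\end{equation}

For the Hubbard model, let \(N_x\) be the electron number in the cell
\(x\). Let \(f_\mu(\beta,h)\) be the grand-canonical free energy of
\begin{equation}
 H_\mu:=H_{\rm Hub}+\sum_x\bigl(\mu(2S-N_x)-e_0\bigr)
 \label{eq:hubbard-mu}
\end{equation}
with the field term \(h\cN\). The free energy at density \(2S\) is the
Legendre transform \(f_{\rm Hub}=\sup_\mu f_\mu\). We prove
\eqref{eq:general-law}, and hence \eqref{eq:bloch}, for \(f_{\rm Hub}\)
too.

Theorem~\ref{thm:general} also applies to competing exchange. For spin
one-half, \(R_{xy}=\frac14-\Sp_x\cdot\Sp_y\) and
\(R_{02}\leq2R_{01}+2R_{12}\). The chain
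\(\sum_x(J_1R_{x,x+1}-J_2R_{x,x+2})\) is thus locally stable for
\(0\leq J_2<J_1/4\), which reaches the boundary of its ferromagnetic
phase \cite{BaderSchilling1979}. Here \(D=(J_1-4J_2)/2\). More generally,
let \(w\geq0\) be any finite-range invariant density annihilating
\(\Omega\). If the zero-energy states in some cube are fully polarized,
averaging \(w\) over that cube gives \eqref{eq:stability}.

\begin{remark}[Scope]
Condition \eqref{eq:stability} is local. We do not know whether the
corresponding inequality for the total Hamiltonian would suffice. Band
touchings and Chern bands are excluded by (B1) and (B3). We obtain no
rate in \eqref{eq:general-law}, and \eqref{eq:bloch} does not assert
spontaneous magnetization at \(h=0\).
\end{remark}

Below, \(C\) and \(c\) are positive constants whose values can vary, and
\(\nabla\) is the forward lattice gradient.

\section{Finite-range reduction and the spin stiffness}
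\label{sec:stiffness}

We first collect rough bounds for \(R_\Lambda\) and use them to truncate
the interaction. We then construct \(D\) and prove the assertion on the
dispersion in Theorem~\ref{thm:general}.

Let \(\Lambda\) be a cube of side \(L\geq2\), and let \(Q\) project onto
\(V^{\otimes\Lambda}\). It commutes with rotations and with every
\(R_{xy}\). For large \(\beta\), put
\(\ell:=\lfloor\sqrt\beta/\log\beta\rfloor\). The defect-free parts of
the next lemma are the preliminary estimates of \cite{CGS2015}.

\begin{lemma}
\label{lem:rough}
\begin{itemize}
\item[(a)] If \(x,y\) are joined by a self-avoiding path \(\gamma\), then
\(QR_{xy}\leq C|\gamma|\sum_{e\in\gamma}QR_e\).
\item[(b)] We have \(R_\Lambda\geq\Nd/2\). On defect-free states of total
spin \(SL^d-k\), we have \(R_\Lambda\geq ckL^{-2}\). In particular,
\(1-\Pi_\Lambda\leq CL^2R_\Lambda\).
\item[(c)] For fixed \(a>0\), large \(\beta\), and \(L\) a multiple of
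\(\ell\),
\(\log\Tr e^{-a\beta R_\Lambda}\leq C(L/\ell)^d\log\beta\).
\end{itemize}
\end{lemma}

\begin{proof}
On \(V^{\otimes\Lambda}\), the transposition \(\tau_e\) of the endpoints
of \(e\) satisfies \(\|(1-\tau_e)\Psi\|\leq2\|R_e\Psi\|\). The operator
\(R_{xy}\) is conjugate to the projection of the last bond of \(\gamma\)
by the transpositions of the other bonds. Telescoping and
Cauchy--Schwarz give (a).

Every bond touching a defect has \(R_e=1\), so \(R_\Lambda\geq\Nd/2\). On
defect-free states of spin \(SL^d-k\),
\[
 \tfrac12kSL^d\leq\tfrac12k(2SL^d-k+1)
 =\sum_{\{x,y\}\subset\Lambda}(S^2-\Sp_x\cdot\Sp_y)
 \leq C\sum_{\{x,y\}\subset\Lambda}R_{xy}.
\]
Apply (a) to paths that change the coordinates in a fixed order. They
have length at most \(dL\), and each bond lies on at most \(CL^{d+1}\) of
them. This proves (b).

For (c), delete bonds to reduce to \(L=\ell\). There are at most
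\(\ell^{dk}\) defect-free multiplets of spin \(S\ell^d-k\). By (b), the
defect-free trace is at most
\((2S\ell^d+1)\sum_k\ell^{dk}e^{-cak\log^2\beta}\leq C\ell^d\).
If the defects occupy a set \(X\), adjoin a copy of \(V\) at each site of
\(X\), and let \(R'\) be the defect-free operator on the resulting spins.
Then \(R_\Lambda\geq|X|/4+R'/2\). The sum over defects thus costs a
factor \((1+Ce^{-a\beta/4})^{\ell^d}\leq2\).
\end{proof}

\begin{lemma}
\label{lem:finite-range}
It suffices to prove Theorem~\ref{thm:general} when, for some
\(n_0\geq1\), \(w\) is supported in \(B_{n_0}\) and
\(w\Pi_{B_{n_0}}=0\).
\end{lemma}

\begin{proof}
The operator \(\mathbb E_{B_n}w\) is nonnegative and rotation invariant.
By Schur's lemma, its compression to the range of \(\Pi_{B_n}\) is the
scalar
\(\langle\Omega,\mathbb E_{B_n}w\,\Omega\rangle\leq\|w-\mathbb E_{B_n}w\|\).
Hence \(\|(\mathbb E_{B_n}w)\Pi_{B_n}\|\) decays faster than any power.
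So does \(\|w-w^{(n)}\|\), where
\[
 w^{(n)}:=(1-\Pi_{B_n})(\mathbb E_{B_n}w)(1-\Pi_{B_n}).
\]
Since \(R_{0e_j}\Pi_{B_n}=0\), each \(w^{(n)}\) satisfies
\eqref{eq:stability}. The difference \(w^{(m)}-w^{(m-1)}\) annihilates
the range of \(\Pi_{B_m}\). It therefore sees only \(O(m^d)\)
configurations of a given Bloch wave, and the limit
\eqref{eq:energy-density} exists by dominated convergence. By
Lemma~\ref{lem:rough}(b),
\[
 \pm(w-w^{(n)})\leq C\sum_{m>n}m^2\|w^{(m)}-w^{(m-1)}\|R_{B_m}.
\]
After regrouping, the right side is at most \(\epsilon_nw^{(n)}\), with
\(\epsilon_n\to0\). Thus \(f\) and \(\varepsilon\) lie between the
corresponding quantities for \((1\pm\epsilon_n)w^{(n)}\). If the theorem
holds for these densities, the matrices \(D^{(n)}\) of \(w^{(n)}\)
converge to a positive definite limit. Letting \(n\to\infty\) gives the
theorem for \(w\).
\end{proof}

Until the end of Section~\ref{sec:free-energy}, \(w\) is as in
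Lemma~\ref{lem:finite-range} and \(s\geq n_0\). The operator \(w\geq0\)
commutes with the projection onto any fixed configuration outside
\(B_s\). Hence \(\cE_s(\Theta)\) increases with \(s\). It does not change
when a constant is added to all the values \(\Theta(\delta_x)\).

Call \(\Theta:\cZ\to\C\) \emph{affine with slope} \(\xi\in\C^d\) if
\(\Theta(\delta_x)-\xi\cdot x\) is constant and \(\Theta\) is translation
invariant on \(\cZ^*\). Its restriction to \(\cZ^*\) is its
\emph{corrector}. Define the Hermitian forms
\begin{equation}
 \cD_s(\xi):=\min\{\cE_s(\Theta):\Theta\text{ affine with slope }\xi\},
 \qquad \cD(\xi):=\lim_{s\to\infty}\cD_s(\xi).
 \label{eq:cell-problem}
\end{equation}
Let \(D_s\) and \(D\) be the real symmetric matrices of their
restrictions to \(\R^d\).

\begin{lemma}
\label{lem:cell}
We have \(\frac12c_0|\xi|^2\leq\cD_s(\xi)\leq\cD(\xi)\leq C|\xi|^2\). For
every \(\epsilon>0\), there are affine functions \(\Theta^\xi\) of slope
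\(\xi\), linear in \(\xi\), whose correctors vanish outside a fixed
finite set of even translation classes, such that
\begin{equation}
 \cE(\Theta^\xi)\leq(1+\epsilon)\cD(\xi).
 \label{eq:finite-corrector}
\end{equation}
\end{lemma}

\begin{proof}
The zero corrector gives the upper bound. By \eqref{eq:stability}, every
\(\Theta\) satisfies
\begin{equation}
 \cE_s(\Theta)\geq\frac{c_0}2\sum_{j=1}^d
 |\Theta(\delta_{e_j})-\Theta(\delta_0)|^2
 +c_0\sum_{\substack{\supp\zeta\subset B_s\\
 \zeta\text{ has a defect at }0}}|\Theta(\zeta)|^2.
 \label{eq:cell-coercive}
\end{equation}
This gives the lower bound. It also bounds each corrector coefficient of
the minimizers in \eqref{eq:cell-problem} for large \(s\). Along a
subsequence, the correctors converge pointwise. By monotonicity in \(s\),
the resulting affine function has \(\cE_s\leq\cD(\xi)\) for every \(s\).
Thus \(\cD(\xi)\) is the minimum of \(\cE\) over affine functions of
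slope \(\xi\).

A defect changes the deficit by a bounded amount, while every other site
of the support raises it by at least one. Hence
\(|\supp\zeta|\leq C\Nd(\zeta)\) on \(\cZ^*\). Let \(\varphi\) be a
corrector, extended by zero to the spin flips. Since \(w\) annihilates
configurations whose support misses \(B_{n_0}\),
\[
 c_0\sum_{[\zeta]}\Nd(\zeta)|\varphi(\zeta)|^2\leq\cE(\varphi)
 \leq C\sum_{[\zeta]}\Nd(\zeta)|\varphi(\zeta)|^2.
\]
The correctors of finite energy therefore form a Hilbert space with norm
\(\cE^{1/2}\), in which truncations to finitely many classes converge.
The minimizer is unique and linear in \(\xi\). It vanishes on odd
configurations because \(w\) preserves parity. Truncating it gives
\eqref{eq:finite-corrector}.
\end{proof}

For a general \(\Theta\), define \(\osc_s(\Theta)^2\) as the sum of the
squared moduli of all second differences of \(x\mapsto\Theta(\delta_x)\)
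within \(B_s\), and of all differences
\(\Theta(\zeta+e_j)-\Theta(\zeta)\) with \(\zeta\in\cZ^*\) and both
supports in \(B_s\). This seminorm vanishes exactly when \(\Theta\)
agrees with an affine function on configurations in \(B_s\). These
configurations are finite in number. With
\(\xi_j=\Theta(\delta_{e_j})-\Theta(\delta_0)\), it follows that
\begin{equation}
 \cD_s(\xi)^{1/2}\leq\cE_s(\Theta)^{1/2}+C_s\osc_s(\Theta).
 \label{eq:almost-affine}
\end{equation}

\begin{proposition}
\label{prop:dispersion}
As \(p\to0\), \(\varepsilon(p)=p\cdot Dp+o(|p|^2)\).
\end{proposition}

\begin{proof}
Take the Bloch wave with \(\Theta(\delta_0)=1\) that agrees with
\(\Theta^{ip}\) on a fixed representative of each class in \(\cZ^*\). Its
norm is at least one. On the configurations meeting \(B_{n_0}\), it
differs from \(\Theta^{ip}\) by \(O(|p|^2)\), apart from a constant on
the spin flips. Hence
\(\varepsilon(p)\leq(1+\epsilon)p\cdot Dp+O_\epsilon(|p|^3)\).

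Conversely, let \(\Theta\) be a normalized Bloch wave of energy
\(O(|p|^2)\). By \eqref{eq:cell-coercive}, its part on \(\cZ^*\) has norm
\(O(|p|)\). Thus \(|\Theta(\delta_0)|=1-O(|p|^2)\) and
\(\osc_s(\Theta)=O_s(|p|^2)\). Now \eqref{eq:almost-affine} gives
\(\cE(\Theta)\geq p\cdot D_sp-O_s(|p|^3)\). Let \(s\to\infty\) and
\(\epsilon\to0\) after \(p\to0\).
\end{proof}

\section{From one magnon to the free energy}
\label{sec:free-energy}

We prove \eqref{eq:general-law}. By compactness, we may assume that
\(h\geq0\) depends on \(\beta\) and that \(\beta h\to b\in[0,b_0]\). The
two bounds are Propositions~\ref{prop:pressure} and~\ref{prop:trial}.

\subsection{Collisions and the comparison with free bosons}

Fix \(s\geq n_0\) and a small \(\epsilon>0\). Let \(\Lambda\) be a cube
of side \(L\), where
\begin{equation}
 L:=\ell\,\lceil\log\beta\rceil^{d+2},\qquad
 m:=\lfloor\beta^{1/4}\rfloor.
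 \label{eq:scales}
\end{equation}
We write \(O^*(a)\) for a quantity bounded by \(C(\log\beta)^Ca\), where
\(C\) may depend on \(s\) and \(\epsilon\). Let \(W_\Lambda\) be the sum
of the \(w_x\) with \(B_{n_0}+x\subset\Lambda\). By
Lemma~\ref{lem:rough}(b), \(W_\Lambda\leq CR_\Lambda\).

Let \(\Lambda'\) be the cube of sites at distance more than \(2m\) from
the complement of \(\Lambda\). Define \(T\) on \(\ell^2(\Lambda')\) by
\begin{equation}
 \langle u,Tu\rangle:=(1-\epsilon)\sum_x\cD_s(\nabla u(x))
 +\frac{\epsilon c_0}2\sum_{\langle xy\rangle\subset\Lambda'}
 |u(x)-u(y)|^2.
 \label{eq:one-body}
\end{equation}
The first sum runs over those \(x\in\Lambda'\) for which every \(x+e_j\)
lies in \(\Lambda'\). On
\(\ell^2(\Lambda)=\ell^2(\Lambda')\oplus\ell^2(\Lambda\setminus\Lambda')\),
put
\[
 \widehat T:=\min\{T,\ell^{-2}\}\oplus\ell^{-2}.
\]
We embed \(V^{\otimes\Lambda}\) isometrically in the bosonic Fock space
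over \(\ell^2(\Lambda)\) by reading \(|j\rangle\) as occupation number
\(j\).

Let \(\Psi\) be a unit vector on \(\Lambda\) with deficit \(k\geq1\), and
suppose that
\begin{equation}
 k=O^*(1),\qquad \langle\Psi,R_\Lambda\Psi\rangle=O^*(\beta^{-1}).
 \label{eq:low-energy}
\end{equation}

\begin{proposition}
\label{prop:comparison}
Uniformly under \eqref{eq:low-energy},
\begin{equation}
 \langle Q\Psi,\dG(\widehat T)Q\Psi\rangle
 \leq\langle\Psi,W_\Lambda\Psi\rangle+O^*(\beta^{-9/8}).
 \label{eq:comparison}
\end{equation}
\end{proposition}

\begin{proof}
Let \(\eta\) range over the defect-free configurations in \(\Lambda\) of
deficit \(k-1\), with occupation numbers \(\eta_x\). Norms in this proof
are \(\ell^2\)-norms in the pair \((x,\eta)\). The left side of
\eqref{eq:comparison} equals \(\|\widehat T^{1/2}\psi\|^2\), where
\(\widehat T\) acts on \(x\) and
\[
 \psi(x;\eta):=\sqrt{\eta_x+1}\,\Psi(\eta+\delta_x).
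\]
This amplitude is zero if \(\eta_x=2S\). Call \((x,\eta)\) a collision if
\(x\in\supp\eta\), and let \(\mathbf1_{\rm col}\) be the indicator of
collisions.

We first construct the extension. Let \(x'=x'(x,\eta)\) be a site of
\(\Lambda\setminus\supp\eta\) closest to \(x\) in graph distance. This
distance is less than \(k\). For \(x\in\Lambda\), and for
\(\zeta\in\cZ^*\) supported in \(\Lambda\), set
\[
 g(\delta_x;\eta):=\Psi(\eta+\delta_{x'}),\qquad
 g(\zeta;\eta):=
 \begin{cases}
 \Psi(\eta\cup\zeta),&\supp\zeta\cap\supp\eta=\emptyset,\\
 0,&\text{otherwise}.
 \end{cases}
\]
Write \(g_1(x;\eta)=g(\delta_x;\eta)\). We claim that
\begin{gather}
 \|g_1\|^2=O^*(1),\qquad\|\nabla g_1\|^2=O^*(\beta^{-1}),
 \label{eq:g-flip}\\
 \sum_{x,\eta}|g(\zeta+x;\eta)|^2=O^*(\beta^{-1})
 \qquad(\zeta\in\cZ^*),
 \label{eq:g-defect}\\
 \|\psi-g_1\|^2\leq C\|\mathbf1_{\rm col}\,g_1\|^2+O^*(\beta^{-1}).
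 \label{eq:g-collision}
\end{gather}
Each coefficient of \(\Psi\) occurs at most \(k(2k+1)^d\) times in
\(g_1\), which gives the first bound. For neighbours \(x,y\), the
difference \(g_1(x;\eta)-g_1(y;\eta)\) is a coefficient of
\((1-\tau_{x'y'})Q\Psi\). For fixed \(x,y,x',y'\), the sum of its squared
modulus over \(\eta\) is zero or at most \(4\|R_{x'y'}Q\Psi\|^2\). Apply
Lemma~\ref{lem:rough}(a) with a path of length at most \(2k\), and sum.
Each bond is counted \(O^*(1)\) times, which gives the second bound. The
left side of \eqref{eq:g-defect} is at most
\(\langle\Psi,\Nd\Psi\rangle\).

Away from collisions, \(\psi=g_1\). At a collision with \(\eta_x=j<2S\),
consider the sites \(x,x'\). On the range of \(\Pi_{\{x,x'\}}\), the
coefficient of \(|j+1,0\rangle\) is a fixed multiple \(\alpha_j\) of that
of \(|j,1\rangle\). For fixed \(x,x',j\), therefore,
\[
 \sum_\eta|\Psi(\eta+\delta_x)-\alpha_j\Psi(\eta+\delta_{x'})|^2
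 \leq C\|R_{xx'}Q\Psi\|^2.
\]
Summing as before proves \eqref{eq:g-collision}.

We next average over translations. Let \(\rho\) be the uniform
probability on \(B_m\), so that \(\|\nabla\rho\|_{\ell^1}\leq C/m\). Put
\[
 G(\zeta;\eta):=\sum_y\rho(y)g(\zeta+y;\eta),\qquad
 G_1(x;\eta):=G(\delta_x;\eta).
\]
These are defined for configurations within distance \(m\) of
\(\Lambda'\). Move one difference onto \(\rho\) and use Young's
inequality with \eqref{eq:g-flip} and \eqref{eq:g-defect}. This gives
\begin{equation}
 \sum_\eta\sum_{x\in\Lambda'}\osc_s\bigl(G(\cdot+x;\eta)\bigr)^2
 =O^*(m^{-2}\beta^{-1}).
 \label{eq:G-oscillation}
\end{equation}

For \(B_s+z\subset\Lambda\), write
\(E(z;\eta)=\cE_s(g(\cdot+z;\eta))\). Call \((z,\eta)\) free if
\(B_s+z\) misses \(\supp\eta\). In that case \(g(\cdot+z;\eta)\),
restricted to \(B_s\), is the component of \(\Psi\) whose configuration
outside \(B_s+z\) is \(\eta\). These components are orthogonal, and
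\(w_z\geq0\) commutes with the projections onto them. Hence
\begin{equation}
 \sum_{(z,\eta)\text{ free}}E(z;\eta)\leq\langle\Psi,W_\Lambda\Psi\rangle,
 \qquad\sum_{z,\eta}E(z;\eta)=O^*(\beta^{-1}).
 \label{eq:free-pairs}
\end{equation}
The second bound follows from \eqref{eq:g-flip} and \eqref{eq:g-defect},
since \(\cE_s\) ignores constants on the spin flips.

For each \(\eta\), at most \(k|B_s|\) sites are not free. Split the
average defining \(G\) accordingly, and apply Cauchy--Schwarz to each
part:
\[
 \cE_s\bigl(G(\cdot+x;\eta)\bigr)^{1/2}
 \leq\Bigl(\sum_{z\text{ free}}\rho(z-x)E(z;\eta)\Bigr)^{1/2}
 +\Bigl(\frac{k|B_s|}{|B_m|}\sum_z\rho(z-x)E(z;\eta)\Bigr)^{1/2}.
\]
Insert this into \eqref{eq:almost-affine} and take the norm in
\((x,\eta)\). By \eqref{eq:G-oscillation} and \eqref{eq:free-pairs},
\begin{equation}
 \Bigl(\sum_\eta\sum_{x\in\Lambda'}\cD_s(\nabla G_1(x;\eta))\Bigr)^{1/2}
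 \leq\langle\Psi,W_\Lambda\Psi\rangle^{1/2}+O^*(\beta^{-5/8}).
 \label{eq:sharp-gradient}
\end{equation}
Let \(u\) equal \(G_1\) on \(\Lambda'\) and zero elsewhere. Since
\(\cD_s(\xi)\geq c_0|\xi|^2/2\), the left side of
\eqref{eq:sharp-gradient} is at least \(\|\widehat T^{1/2}u\|\).

It remains to compare \(u\) with \(\psi\). On \(\Lambda'\), the squared
norm of \(G_1-g_1\) is at most \(Cm^2\|\nabla g_1\|^2\). For the boundary
layer, use the bound
\(|v(x)|^2\leq2L^{-1}\sum|v|^2+2L\sum|\nabla v|^2\) on each coordinate
line of \(\Lambda\). Together these give
\[
 \|u-g_1\|^2\leq C(m^2+mL)\|\nabla g_1\|^2+\frac{Cm}L\|g_1\|^2
 =O^*(\beta^{-1/4}).
\]
Jensen's inequality gives
\(\|\mathbf1_{\rm col}\,u\|^2\leq k|B_m|^{-1}\|g_1\|^2=O^*(\beta^{-1/4})\).
By \eqref{eq:g-collision}, \(\|\psi-u\|^2=O^*(\beta^{-1/4})\). Since
\(\widehat T\leq\ell^{-2}\), we conclude that
\[
 \|\widehat T^{1/2}\psi\|
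 \leq\langle\Psi,W_\Lambda\Psi\rangle^{1/2}+O^*(\beta^{-5/8}).
\]
Squaring and using \(W_\Lambda\leq CR_\Lambda\) proves
\eqref{eq:comparison}.
\end{proof}

\subsection{The upper bound on the pressure}

We compare \(T\) with its periodic version and then sum over the
low-energy multiplets. Let \(t_1\leq t_2\leq\cdots\) be the eigenvalues
of \(T\). Let \(T^{\rm per}\) be the operator with form
\(\sum_{x\in\Lambda'}\cD_s(\nabla u(x))\) and periodic boundary
conditions. Its ordered eigenvalues \(t_j^{\rm per}\) are the values of
\[
 t^{\rm per}(p):=\cD_s(e^{ip_1}-1,\ldots,e^{ip_d}-1)
\]
at the periodic momenta \(p\in[-\pi,\pi)^d\) of \(\Lambda'\).

\begin{lemma}
\label{lem:periodic}
For large \(\beta\), there is \(n\leq C_\epsilon(L/\ell)^{d-1}\) such
that
\[
 t_{j+n}\geq\min\{(1-C\epsilon)t_j^{\rm per},\ell^{-2}\}
 \qquad(1\leq j\leq|\Lambda'|-n),
\]
with \(C\) independent of \(\epsilon\).
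\end{lemma}

\begin{proof}
Partition \(\Lambda'\) into boxes with sides between \(\epsilon^2\ell\)
and \(2\epsilon^2\ell\). Let \(X\) be the union of those within distance
\(2\ell\) of the boundary, and let \(n\) be their number. If \(u\) has
mean zero on each of them, the Poincar\'e inequality and
\eqref{eq:one-body} give
\(\|\mathbf1_Xu\|^2\leq C\epsilon^3\ell^2\langle u,Tu\rangle\).
Choose \(0\leq\chi\leq1\) with \(|\nabla\chi|\leq C/\ell\), equal to zero
within distance two of the boundary and to one beyond distance \(\ell\).
The product rule gives
\[
 \langle\chi u,T^{\rm per}\chi u\rangle
 \leq(1+C\epsilon)\langle u,Tu\rangle.
\]
If also \(\langle u,Tu\rangle\leq\ell^{-2}\|u\|^2\), then
\(\|\chi u\|^2\geq(1-C\epsilon^3)\|u\|^2\). The span of the first \(j+n\)
eigenvectors of \(T\) contains a \(j\)-dimensional space satisfying the
mean-zero conditions. The min--max principle proves the claim.
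\end{proof}

\begin{proposition}
\label{prop:pressure}
\[
 \liminf_{\beta\to\infty}\beta^{1+d/2}f(\beta,h)
 \geq-\frac{\Li_{1+d/2}(e^{-b})}{(4\pi)^{d/2}\sqrt{\det D}}.
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:stability} to a fraction \(\epsilon\) of \(H\), and drop
the nonnegative terms joining different translates of \(\Lambda\). This
gives \(-\beta f\leq L^{-d}\log Z\), where
\[
 Z:=\Tr e^{-\beta(H_\Lambda+h\cN_\Lambda)},\qquad
 H_\Lambda:=(1-\epsilon)W_\Lambda+\epsilon c_0R_\Lambda.
\]
For large \(\beta\), we have
\(h\cN_\Lambda\geq-Ch\Nd\geq-H_\Lambda/4\). Set
\(E_*:=\beta^{-1}(L/\ell)^d\log^2\beta\). By Lemma~\ref{lem:rough}(c),
the eigenvalues of \(H_\Lambda\) above \(E_*\) contribute at most
\(e^{-\beta E_*/4}\Tr e^{-\beta H_\Lambda/2}\leq1\) to \(Z\).

A unit vector \(\Psi\) in the remaining spectral subspace has
\(\langle\Psi,R_\Lambda\Psi\rangle=O^*(\beta^{-1})\), and hence
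\(\|Q\Psi\|^2=1-O^*(\beta^{-1})\). If it has total spin \(SL^d-k\), so
does \(Q\Psi\). By Lemma~\ref{lem:rough}(b), \(k\) is then an integer
between zero and some \(K=O^*(1)\), with \(K\geq1\).

Let \(E_{k,j}\leq E_*\) be the ordered eigenvalues of \(H_\Lambda\) on
highest-weight vectors of deficit \(k\). Let \(\widehat E_{k,j}\) be the
ordered eigenvalues of \(\dG(\widehat T)\) on \(k\) bosons. Apply
Proposition~\ref{prop:comparison} on the span of the first \(j\)
eigenvectors, where \(Q\) is injective. By min--max,
\[
 (1-\epsilon)\widehat E_{k,j}\leq E_{k,j}+o(\beta^{-1})
\]
uniformly in \(k\) and \(j\). The case \(k=0\) is trivial. Each multiplet
has at most \(2SL^d+1\) states, all with deficit at least \(k\). Since
\(1\leq e^{1-k/K}\) for \(k\leq K\), we obtain
\[
 \log Z\leq C\log\beta
 -\Tr\log\bigl(1-e^{-(1-\epsilon)\beta\widehat T-\beta h-1/K}\bigr).
\]

Each of the lowest \(n+1\) modes contributes \(O(\log\beta)\). The modes
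with eigenvalue \(\ell^{-2}\) contribute \(O(L^de^{-c\log^2\beta})\) in
total. Lemma~\ref{lem:periodic} therefore gives
\[
 \log Z\leq-\sum_{p\ne0}
 \log\bigl(1-e^{-(1-C\epsilon)\beta t^{\rm per}(p)-\beta h}\bigr)
 +C_\epsilon(L/\ell)^{d-1}\log\beta.
\]
By \eqref{eq:scales}, the last term is \(o(L^d\beta^{-d/2})\). We have
\(t^{\rm per}(p)=p\cdot D_sp+O(|p|^3)\) and
\(t^{\rm per}(p)\geq c|p|^2\). In the variable \(\sqrt\beta\,p\), the sum
is a Riemann sum whose mesh tends to zero. It is dominated by the
integrable, radially decreasing function \(-\log(1-e^{-c|p|^2})\). Thus
\[
 \limsup_{\beta\to\infty}\frac{\beta^{d/2}}{L^d}\log Z
 \leq\frac{\Li_{1+d/2}(e^{-b})}
 {(4\pi(1-C\epsilon))^{d/2}\sqrt{\det D_s}}.
\]
Let \(\epsilon\to0\) and \(s\to\infty\).
\end{proof}

\subsection{Dressed trial states}

We now take \(\Lambda=\{1,\ldots,L\}^d\) and keep the number \(k\) of
magnons fixed as \(L\to\infty\). For a symmetric function
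\(F\in C_c^\infty((0,1)^{dk})\), put
\[
 \Psi_F^0:=\bigl(k!\,(2SL^d)^k\bigr)^{-1/2}
 \sum_{x_1,\ldots,x_k\in\Lambda}F(x_1/L,\ldots,x_k/L)
 S_{x_1}^-\cdots S_{x_k}^-\Omega.
\]
Take \(\Theta^\xi\) from Lemma~\ref{lem:cell}. Choose representatives
\(\zeta\) of the classes in its corrector, all supported in a cube
\(B_r\) with \(r\geq1\). Define an even operator on \(B_r\) by
\[
 A_0:=\sum_\zeta\sum_{j=1}^d\Theta^{e_j}(\zeta)\,
 |\zeta\rangle\bigl(\langle\delta_{e_j}|-\langle\delta_0|\bigr).
\]
Let \(A_x\) be its translates, and set
\(\Psi_F:=(1+\sum_xA_x)\Psi_F^0\). This vector has deficit \(k\). For
large \(L\), it is in the state \(|0\rangle\) at all sites within
distance \(c_FL\) of the boundary.

\begin{lemma}
\label{lem:trial}
As \(L\to\infty\), \(\|\Psi_F\|\to\|F\|_2\), and
\begin{equation}
 \lim_{L\to\infty}L^2\langle\Psi_F,W_\Lambda\Psi_F\rangle
 \leq(1+\epsilon)\sum_{i=1}^k\int\overline{\partial_iF}\cdot D\,\partial_iF,
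 \label{eq:trial-energy}
\end{equation}
where \(\partial_i\) is the gradient in the \(i\)-th variable.
\end{lemma}

\begin{proof}
Tuples with a repeated site form a fraction \(O(L^{-d})\) of all tuples,
so \(\|\Psi_F^0\|\to\|F\|_2\).

Suppose that an operator \(M\) is supported in a cube \(X\) of fixed size
and that \(M\Pi_X=0\). Then \(M\) annihilates
\((\sum_{x\in X}S_x^-)^j\Omega\) for every \(j\). In computing
\(M\Psi_F^0\), we may therefore subtract from \(F\) its value with all
variables in \(X\) moved to the centre of \(X\). The terms with no
variable in \(X\) vanish. Those with \(j\geq1\) variables in \(X\) have
total squared norm \(O(L^{-jd-2})\). For two such operators with disjoint
supports we subtract twice, and obtain
\(\|MM'\Psi_F^0\|^2=O(L^{-2d-4})\).

These observations apply to \(A_x\) and to \(w_y^{1/2}\). The vectors
\(A_x\Psi_F^0\) and \(A_{x'}\Psi_F^0\) are orthogonal when the supports
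of \(A_x\) and \(A_{x'}\) are disjoint, because their defects lie in
different places. Hence \(\|\Psi_F-\Psi_F^0\|^2=O(L^{-2})\).

Write \(x\sim y\) if \(B_r+x\) meets \(B_{n_0}+y\). Then
\[
 w_y^{1/2}\Psi_F=M_y\Psi_F^0+\sum_{x\not\sim y}A_xw_y^{1/2}\Psi_F^0,
 \qquad M_y:=w_y^{1/2}\Bigl(1+\sum_{x\sim y}A_x\Bigr).
\]
By the same orthogonality, the squared norms of the last sum add up to
\(O(L^{-4})\) over all \(y\). The operator \(M_y\) is supported in
\(X_y=B_{n_0+2r}+y\), and \(M_y\Pi_{X_y}=0\). The squared norms of the
terms with at least two variables in \(X_y\) add up to \(O(L^{-d-2})\).

In the terms with exactly one variable in \(X_y\), expand \(F\) to first
order in that variable. The remainders again add up to \(O(L^{-4})\). By
the definition of \(A_x\),
\[
 \Bigl\|M_0\sum_{x\in X_0}(\xi\cdot x)|\delta_x\rangle\Bigr\|^2
 =\cE(\Theta^\xi).
\]
Summing over \(y\) and the other variables, we find that the limit in
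\eqref{eq:trial-energy} equals \(\sum_i\int\cE(\Theta^{\partial_iF})\).
Apply \eqref{eq:finite-corrector}. The antisymmetric part of \(\cD\)
integrates to zero because \(F\) has compact support.
\end{proof}

\begin{proposition}
\label{prop:trial}
\[
 \limsup_{\beta\to\infty}\beta^{1+d/2}f(\beta,h)
 \leq-\frac{\Li_{1+d/2}(e^{-b})}{(4\pi)^{d/2}\sqrt{\det D}}.
\]
\end{proposition}

\begin{proof}
Fix \(a>0\) and put \(L=\lfloor a\sqrt\beta\rfloor\). Choose a
finite-dimensional space of functions \(F\) for each of finitely many
\(k\). In each translate of \(\Lambda\), take the Gibbs state of
\(W_\Lambda+h\cN_\Lambda\) compressed to the span of \(\Omega\) and the
vectors \(\Psi_F\). In the product of these states, every \(w_x\)
crossing a boundary has expectation zero. By the Gibbs variational
principle, \(-\beta fL^d\) is at least the logarithm of the compressed
partition function.

Lemma~\ref{lem:trial} and polarization give the limits of the Gram and
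energy matrices. Let \(\beta\to\infty\), and then enlarge the trial
spaces to a form core in every sector. With
\(\mathsf K=-\operatorname{div}D\operatorname{grad}\) on the unit cube
with Dirichlet boundary conditions, we obtain
\[
 \liminf_{\beta\to\infty}\bigl(-\beta^{1+d/2}f\bigr)
 \geq\sum_{j\geq1}\frac{e^{-jb}}j\,a^{-d}
 \Tr e^{-j(1+\epsilon)a^{-2}\mathsf K}.
\]
By Weyl's law,
\(\Tr e^{-t\mathsf K}\sim(4\pi t)^{-d/2}(\det D)^{-1/2}\) as \(t\to0\).
Let \(a\to\infty\), using Fatou's lemma, and then let \(\epsilon\to0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For finite-range densities, combine Propositions~\ref{prop:dispersion},
\ref{prop:pressure} and~\ref{prop:trial}. Lemma~\ref{lem:finite-range}
gives the general case.
\end{proof}

\section{Hubbard models with a narrow band}
\label{sec:hubbard}

We verify local stability for the Hamiltonian \eqref{eq:hubbard-mu} and
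deduce Theorem~\ref{thm:hubbard}. Assume (B1)--(B3) and fix \(U>0\).

For small \(\lambda\), the spectrum of
\(\mathsf t_\lambda=\mathsf t+\lambda\mathsf t'\) lies in
\((-\Delta/4,\Delta/4)\cup(3\Delta/4,\infty)\). Let \(P_\lambda\) project
onto the first part. Its Bloch matrix is analytic in the momentum and in
\(\lambda\). So is that of the unitary
\[
 \bigl(P_\lambda P_0+(1-P_\lambda)(1-P_0)\bigr)
 \bigl(1-(P_\lambda-P_0)^2\bigr)^{-1/2},
\]
which carries the basis in (B3) to a basis adapted to \(P_\lambda\). By
periodicity, finitely many translation classes of edges suffice to
connect the graph in (B2). The corresponding entries of \(P_\lambda\),
and its diagonal entries, stay bounded away from zero. Thus all the
constants below are uniform for small \(\lambda\). The kernel of
\(P_\lambda\mathsf t_\lambda\) is \(O(|\lambda|)\) in every polynomially
weighted norm. From now on we write \(P\) for \(P_\lambda\).

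Let \(\mathfrak h\) be the Fock space of the \(\nu\) Wannier orbitals of
one cell. Let \(V\) be the multiplet generated by filling the \(2S\)
lower orbitals with up spins. Then \(\Omega\) is the polarized state.
This change of basis preserves almost locality. It also preserves the
free energy, as one sees on tori with periodized Wannier functions.

For formal sums of translates, write \(X\succeq Y\) if \(X-Y\) can be
regrouped as the sum of the translates of a nonnegative, almost local
operator that commutes with rotations and with the particle number. Put
\(R=\sum_{\langle xy\rangle}R_{xy}\).

\begin{proposition}
\label{prop:hubbard-stability}
There are \(\mu_0,\lambda_0,c_0>0\) such that \(H_\mu\succeq c_0R\) for
\(\mu_0/2\leq\mu\leq\mu_0\) and \(|\lambda|\leq\lambda_0\).
\end{proposition}

\begin{proof}
Split \(c_{u\sigma}=a_{u\sigma}+a'_{u\sigma}\) into its components in the
ranges of \(P\) and \(1-P\), so that
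\(\{a_{u\sigma},a^*_{v\tau}\}=\delta_{\sigma\tau}P_{uv}\). Define
\[
 Y_{uv}:=a_{u\uparrow}a_{v\downarrow}-a_{u\downarrow}a_{v\uparrow}=Y_{vu},
 \qquad \pi_u:=\tfrac12Y_{uu},\qquad
 q_u:=P_{uu}-\sum_\sigma a^*_{u\sigma}a_{u\sigma}.
\]
Let \(N_x^{\rm low}\) and \(N_x^{\rm up}\) count the electrons in the
lower and upper Wannier orbitals of the cell \(x\). Up to regrouping,
\[
 M:=\sum_x(2S-N_x^{\rm low})=\sum_uq_u,\qquad
 N^{\rm up}:=\sum_xN_x^{\rm up}
 =\sum_{u,\sigma}a'^*_{u\sigma}a'_{u\sigma}.
\]
The anticommutation relations give
\begin{gather}
 \pi_u\pi_u^*-\pi_u^*\pi_u=P_{uu}q_u,
 \label{eq:pair-commutator}\\
 [q_z,Y_{uv}]=P_{uz}Y_{zv}+P_{vz}Y_{uz},
 \label{eq:density-commutator}\\
 a_{z\sigma}Y_{uv}+a_{u\sigma}Y_{vz}+a_{v\sigma}Y_{zu}=0.
 \label{eq:three-term}
\end{gather}
Identities like \eqref{eq:pair-commutator} are familiar from
band-projected Hubbard interactions \cite{TPTH2016}.

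We first omit the dispersion of the lowest band and consider
\[
 H'_\mu:=\dG\bigl((1-P)\mathsf t_\lambda\bigr)
 +U\sum_un_{u\uparrow}n_{u\downarrow}+\mu(M-N^{\rm up}).
\]
The operator \((1-P)(\mathsf t_\lambda-\Delta/2)\) has a rapidly decaying
square root. The first term is therefore \(\succeq\Delta N^{\rm up}/2\).
Moreover,
\[
 \pi_u=c_{u\uparrow}c_{u\downarrow}-c_{u\uparrow}a'_{u\downarrow}
 +a_{u\downarrow}a'_{u\uparrow},
 \qquad\text{so}\qquad
 \pi_u^*\pi_u\leq3n_{u\uparrow}n_{u\downarrow}
 +3\sum_\sigma a'^*_{u\sigma}a'_{u\sigma}.
\]
For some \(\mu_0>0\), it follows that
\(H'_0\succeq2\mu_0(N^{\rm up}+\sum_u\pi_u^*\pi_u/P_{uu})\). Let
\(\mu\in[\mu_0/2,\mu_0]\) and \(0<\mu'\leq\mu_0/4\). Rewrite
\((\mu-\mu')M\) by \eqref{eq:pair-commutator}. Since \(P_{uu}\leq1\),
\begin{equation}
 H'_\mu\succeq\frac{\mu_0}4\,\mathcal G+\mu'M,\qquad
 \mathcal G:=N^{\rm up}+\sum_u(\pi_u^*\pi_u+\pi_u\pi_u^*).
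 \label{eq:on-site-control}
\end{equation}

We next show that \(\mathcal G\) controls every singlet pair. For a
vector \(\Psi\), put \(\kappa_z=\|\pi_z\Psi\|+\|\pi_z^*\Psi\|\). By
\eqref{eq:pair-commutator}, \(\|q_z\Psi\|\leq C\kappa_z\). Taking \(v=u\)
in \eqref{eq:density-commutator} gives \([q_z,\pi_u]=P_{uz}Y_{uz}\).
Hence, on each of the connecting edges \(\{u,z\}\) chosen above,
\begin{equation}
 \|Y_{uz}\Psi\|\leq C(\kappa_u+\kappa_z).
 \label{eq:edge-pair}
\end{equation}
For arbitrary \(u,v,z\), write
\[
 P_{zz}Y_{uv}=\sum_\sigma a^*_{z\sigma}a_{z\sigma}Y_{uv}
 +[q_z,Y_{uv}]+Y_{uv}q_z.
\]
Equations \eqref{eq:three-term} and \eqref{eq:density-commutator} then
give
\begin{equation}
 \|Y_{uv}\Psi\|\leq C\bigl(\|Y_{uz}\Psi\|+\|Y_{zv}\Psi\|+\kappa_z\bigr).
 \label{eq:pair-triangle}
\end{equation}
By periodicity, \(u\) and \(v\) are joined by a path \(\gamma_{uv}\) of
connecting edges with length at most \(C(1+|u-v|)\), where \(|u-v|\) is
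the distance between their cells. Apply \eqref{eq:pair-triangle} at the
midpoint of the path and iterate, ending with \eqref{eq:edge-pair}. The
depth of the iteration is logarithmic in the length. Therefore
\[
 Y_{uv}^*Y_{uv}\leq C(1+|u-v|)^C
 \sum_{z\in\gamma_{uv}}(\pi_z^*\pi_z+\pi_z\pi_z^*).
\]

For lower Wannier functions \(\phi,\phi'\), put
\(Y(\phi,\phi')=c_\uparrow(\phi)c_\downarrow(\phi')
-c_\downarrow(\phi)c_\uparrow(\phi')\). This is a combination of the
\(Y_{uv}\) with coefficients of modulus \(|\phi(u)\phi'(v)|\), which
decay faster than any power. For adjacent cells \(x,y\), let
\[
 \mathcal Y_{xy}:=N_x^{\rm up}+N_y^{\rm up}
 +\sum_{\phi,\phi'}Y(\phi,\phi')^*Y(\phi,\phi'),
\]
where \(\phi,\phi'\) range over the \(4S\) lower orbitals of the two
cells. Cauchy--Schwarz gives
\(C\mathcal G\succeq\sum_{\langle xy\rangle}\mathcal Y_{xy}\).

The kernel of \(\mathcal Y_{xy}\) consists of the states with no upper
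electron and with maximal spin for their particle number. On this kernel,
the integer \(4S-N_x^{\rm low}-N_y^{\rm low}\) is nonnegative, and it
vanishes exactly on the range of \(\Pi_{\{x,y\}}\). It also commutes with
\(\mathcal Y_{xy}\). As the two-cell space is finite dimensional,
\[
 C\mathcal Y_{xy}+4S-N_x^{\rm low}-N_y^{\rm low}\geq R_{xy}.
\]
Summation gives \(C\mathcal G+2dM\succeq R\). Choosing \(\mu'\) small in
\eqref{eq:on-site-control}, we obtain \(H'_\mu\succeq2c_0R\), with
\(c_0>0\) independent of \(\lambda\).

Finally, \(H_\mu-H'_\mu\) is the sum of the terms
\[
 \langle\phi,\mathsf t_\lambda\phi'\rangle
 \Bigl(\sum_\sigma c^*_\sigma(\phi)c_\sigma(\phi')-\delta_{\phi\phi'}\Bigr)
\]
over all lower Wannier functions. Let \(X\) be a smallest cube of side at
least two containing the cells of \(\phi\) and \(\phi'\). Such a term and
its adjoint are rotation invariant and annihilate \(\Omega\), so they
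annihilate the range of \(\Pi_X\). By Lemma~\ref{lem:rough}(b), their sum
is at least
\(-C|\langle\phi,\mathsf t_\lambda\phi'\rangle|
(\operatorname{diam}X)^2R_X\). The coefficients are \(O(|\lambda|)\) and
decay rapidly. Hence \(H_\mu-H'_\mu\succeq-C|\lambda|R\), and it suffices
to take \(C\lambda_0\leq c_0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hubbard}]
The energy per cell of \(H_\mu\) vanishes in \(\Omega\). By
Proposition~\ref{prop:hubbard-stability}, \(H_\mu\) has a density
satisfying \eqref{eq:stability} for \(\mu\in[\mu_0/2,\mu_0]\). Thus
Theorem~\ref{thm:general} applies to \(f_\mu\).

The density conserves the particle number. A configuration whose particle
number differs from that of \(\Omega\) contains a defect. Normalized
Bloch waves made of such configurations have energy at least \(c_0\). For
small \(p\), the infimum in \eqref{eq:dispersion} may therefore be taken
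over neutral waves, on which the chemical potential has no effect. In
particular, \(D\) does not depend on \(\mu\).

Let \(0\leq\beta h\leq b_0\). The values of \(f_\mu\) at \(\mu_0/2\),
\(3\mu_0/4\) and \(\mu_0\) agree up to \(o(\beta^{-1-d/2})\). By
concavity in \(\mu\),
\[
 f_\mu\leq f_{3\mu_0/4}+o(\beta^{-1-d/2})
\]
uniformly on bounded sets of \(\mu\). Outside a fixed bounded set, the
empty or the completely filled trial state gives \(f_\mu\leq-1\). Hence
\(f_{\rm Hub}=f_{3\mu_0/4}+o(\beta^{-1-d/2})\). This proves
\eqref{eq:general-law} for \(f_{\rm Hub}\), and \eqref{eq:hubbard-law} is
the case \(h=0\).
\end{proof}

\begin{remark}[Tasaki's models]
\label{rem:tasaki}
Place one orbital at each vertex \(x\) and one on each edge \(e\) of
\(\Z^d\). For \(\theta>0\), define
\[
 \alpha_x=\mathbf1_x-\theta\sum_{e\ni x}\mathbf1_e,\qquad
 \alpha'_e=\mathbf1_e+\theta\sum_{x\in e}\mathbf1_x.
\]
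The models of \cite{Tasaki1992,Tasaki1995} on this lattice correspond to
\(\mathsf t=\sum_e|\alpha'_e\rangle\langle\alpha'_e|\) and
\(\mathsf t'=-\sum_x|\alpha_x\rangle\langle\alpha_x|\). The two families
are mutually orthogonal and together span \(\ell^2(\mathcal L)\). Both
Gram matrices are at least the identity. This gives (B1), and symmetric
orthonormalization gives (B3) with \(S=\frac12\).

A vector in \(\ker\mathsf t\) is determined by its values at the
vertices. The restriction of \(\alpha_x\) to a component of the graph in
(B2) lies in \(\ker\mathsf t\), so it is either \(\alpha_x\) or zero. The
supports of neighbouring \(\alpha_x\) overlap, which proves (B2).
Theorem~\ref{thm:hubbard} thus applies for all \(d\geq1\), \(\theta>0\)
and \(U>0\).
\end{remark}

\end{document}
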